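\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Assumption}[Proposition]{Assumption}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Remark}[Proposition]{Remark}
\newtheorem{Note}[Proposition]{Note}
\def\RR{\mathbb{R}}\def\CC{\mathbb{C}}\def\ZZ{\mathbb{Z}}
\def\cH{\mathcal{H}}\def\cK{\mathcal{K}}\def\cL{\mathcal{L}}
\def\cR{\mathcal{R}}\def\cN{\mathcal{N}}\def\cD{\mathcal{D}}
\def\cY{\mathcal{Y}}\def\cT{\mathcal{T}}\def\cA{\mathcal{A}}
\def\ec{\mathsf{e}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\begin{document}

\title[Landau damping in galaxies of infinite extent]{Linear Landau damping
in self-gravitating spherical galaxies of infinite extent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
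We study the gravitational Vlasov--Poisson system in $\RR^3$, linearized at a
steady state $F(E)$, $F'<0$, of finite mass and infinite radius, whose
potential is analytic up to $r=\infty$. The Plummer sphere and H\'enon's
isochrone are examples. There is no external field and no small parameter, and
the perturbation need not have any symmetry.

We prove that such a galaxy has no oscillating modes, and that the
gravitational field of every finite energy perturbation converges in $L^2$ as
$t\to\pm\infty$, up to an infinitesimal translation.

An undamped mode would have to decouple from infinitely many families of
resonant orbits. We show that this is impossible by analyzing the resonances
of high order in the complex domain.

\medskip
\noindent{\bf Keywords:} Landau damping, Vlasov--Poisson system, embedded
eigenvalues, Plummer model, complex scaling.
\end{abstract}

\maketitle
\tableofcontents

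\section{Introduction and overview of results}

Whether a disturbed galaxy settles down, although its stars do not collide, is
a question going back to Lynden-Bell \cite{LB}. The standard model is
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf-\nabla U\cdot\nabla_vf=0,\qquad
\Delta U=4\pi\int f\,dv,\qquad x,v\in\RR^3 .
\end{equation}
Steady states that decrease with the particle energy are linearly stable
\cite{An,DFB,KS}, and those of compact support are orbitally stable
\cite{LMR}. Stability does not decide between relaxation and permanent
oscillation. For homogeneous equilibria, Landau damping is understood even
nonlinearly \cite{MV}. In a galaxy the particles are trapped, and the linear
problem already has two obstructions. One is the presence of eigenvalues in
gaps of the essential spectrum, for which there are criteria \cite{Ma,HRS,Ku}.
The other is the presence of embedded eigenvalues.

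The damping theorems known to us remove embedded eigenvalues by making
self-gravity weak. Had\v zi\'c, Rein, Schrecker and Straub \cite{HRSS} proved
time averaged damping for radial perturbations of sufficiently regular shells
of small mass and fixed angular momentum around a central point mass.
Had\v zi\'c and Schrecker \cite{HS} obtained decay rates, again for radial
perturbations of small polytropes around a point mass. Related perturbative
results concern small data in an external Kepler field \cite{CL} and small BGK
waves \cite{HM}. We know of no proof of damping for a galaxy bound by its own
gravity. The question is delicate, since numerical work finds nonradial modes
that are damped only very weakly \cite{We,FP}.

Here we prove linear damping, for all perturbations, for a class of
self-gravitating galaxies that contains the Plummer and isochrone models. The
strategy comes from the proof by Costin, Lebowitz and Tanveer \cite{CLT} that
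a periodically forced Coulomb system ionizes at any forcing strength. They
observed that a bound state can send no flux into any of infinitely many open
channels. This overdetermines it, and the asymptotics in the channel index
then give a contradiction. The Kepler tail of a galaxy supplies infinitely
many channels too: since orbital periods are unbounded, each frequency
resonates with the $n$th harmonic of some orbits for every large $n$.

\subsection{The steady states}
Let $r=|x|$ and $E=|v|^2/2+\Phi(r)$. Let $F(E)$ be a steady solution of
(\ref{VP}) with potential $\Phi$, $\Phi(\infty)=0$, density $\rho_0$ and total
mass $1$.

\begin{Assumption}\label{A1}
$\Phi$ is a real analytic function of $r^2\in[0,\infty)$, and of $1/r$ near
$r=\infty$. Furthermore $F=0$ for $E\ge0$, $F'<0$ on $[\Phi(0),0)$, and
$(-E)^{-5/2}F(E)$ is real analytic on $[\Phi(0),0]$.
\end{Assumption}

The Plummer sphere has $\Phi=-(1+r^2)^{-1/2}$ and $F=c(-E)^{7/2}$. The
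isochrone has $\Phi=-(1+\sqrt{1+r^2})^{-1}$ and
$4\pi\rho_0=\Phi^4[(1+\Phi)^{-3}+(1+\Phi)^{-2}]$. This is a series
$\sum_{k\ge4}c_k(-\Phi)^k$ with $c_k>0$ and radius of convergence $1$. Hence
$F=\sum_{k\ge4}c_k'(-E)^{k-3/2}$ with $c'_k>0$ and the same radius, while
$\Phi(0)=-1/2$. Thus both models satisfy Assumption~\ref{A1}.

\subsection{Setting}
Write the perturbation of $F$ as $|F'|g$. The linearized system is
\begin{equation}\label{lin}
\partial_tg=-D(g+U),\qquad \Delta U=4\pi\int|F'|g\,dv,\qquad
D=v\cdot\nabla_x-\nabla\Phi\cdot\nabla_v .
\end{equation}
We take $g$ in the energy space $\cH=L^2(\{E<0\},|F'|\,dx\,dv)$, where
$\Omega=iD$ is self-adjoint. Potentials lie in $X=\dot H^1(\RR^3)$, with
$\|U\|_X^2=(4\pi)^{-1}\|\nabla U\|_2^2$. We have
\begin{equation}\label{moments}
\sigma(r):=\int|F'|\,dv=-\frac{\rho_0'}{\Phi'}\le\frac C{(1+r)^{3}},\qquad
\int|F'|v_jv_k\,dv=\rho_0\delta_{jk}.
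\end{equation}
By Hardy's inequality and Rellich's theorem the inclusion $\iota:X\to\cH$ is
compact. Also $\Omega\iota$ is bounded. In (\ref{lin}), $U=-\iota^*g$, so that
\[
g(t)=e^{it\cL}g(0),\qquad \cL=\Omega A,\qquad A=1-\iota\iota^* ,
\]
and $\cL$ is a bounded perturbation of $\Omega$.

\subsection{Damping}
By (\ref{moments}), $\iota^*\partial_k\Phi=\partial_k\Phi$. Thus $A$ vanishes
on $\cN=\operatorname{span}\{\partial_1\Phi,\partial_2\Phi,\partial_3\Phi\}$,
the space of infinitesimal translations. Galilean boosts give the solutions
$g=v_k+t\partial_k\Phi$. We therefore call a solution \emph{damped} if there
are $\xi(t)\in\CC^3$ and a stationary solution of (\ref{lin}), with potential
$U_\infty$, such that
\begin{equation}\label{damp}
\big\|\nabla\big(U(t)+\xi(t)\cdot\nabla\Phi-U_\infty\big)\big\|_{L^2(\RR^3)}
\to0\quad\text{as } t\to\pm\infty .
\end{equation}

\subsection{The homogeneous equation}
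Laplace transforming (\ref{lin}) and eliminating $g$ gives an equation for the
potential, with homogeneous part
\[
U=\cK(z)U,\qquad \cK(z)=\iota^*\Omega(\Omega-z)^{-1}\iota,\qquad z\notin\RR .
\]
The operator $\cK(z)$ is compact on $X$.

\begin{Definition}\label{nonrad}
Let $\lambda\in\RR\setminus\{0\}$. We call $U\in X$ \emph{nonradiating} at the
frequency $\lambda$ if $\cK(\lambda e^{\pm i\epsilon})U\to U$ in $X$ as
$\epsilon\downarrow0$, for both signs.
\end{Definition}

\begin{Note}\label{sym}
Reversal of $v$ and complex conjugation give $\cK(-z)=\cK(z)$ and
$\overline{\cK(z)U}=\cK(\bar z)\overline U$. If $Y$ is a spherical harmonic,
then by rotation invariance the space $X_Y$ of potentials $u(r)Y(x/r)$ reduces
$\cK(z)$. In studying nonradiating potentials we may thus assume that
$\lambda>0$ and $U=uY$ with $u$ and $Y$ real.
\end{Note}

\section{Main results}

Assumption \ref{A1} is in force throughout.

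\begin{Theorem}\label{T1}
Every solution of (\ref{lin}) with $g(0)\in\cH$ is damped. In (\ref{damp}),
$\xi(t)/t$ tends to the total momentum $\iint v|F'|g(0)\,dx\,dv$. One can take
$\xi=0$ if $g(0)$ is spherically symmetric, and $U_\infty=0$ if $g(0)$ lies in
$\cR:=\overline{\operatorname{Ran}D}$.
\end{Theorem}

The space $\cR$ is the closure of the dynamically accessible perturbations.
The proof, given in \S\ref{pT1}, rests on the next two results.

\begin{Theorem}\label{T2}
The operator $\cL$ has no nonzero eigenvalue.
\end{Theorem}

The proof is in \S\ref{pT2}.

\begin{Theorem}\label{T3}
For every real $\lambda\ne0$, the only nonradiating potential is $U=0$.
\end{Theorem}

This is the main step. Its proof occupies \S\ref{S2}--\S\ref{pT3}.

\begin{Remark}
The results are linear and give no rate of decay. They do not cover models of
finite radius, such as King's. For those, only finitely many channels are open
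at a given frequency and angular degree, and the spectrum can have gaps.
\end{Remark}

\section{Proofs}

{\bf Outline of the ideas.} A nonradiating potential has zero Fourier
coefficient on every distant resonant orbit. These coefficients can be
exponentially small in the order of the resonance, so we study them in the
complex domain. Retarded solutions of the homogeneous equation continue to a
sector below the real $r$ axis, and advanced ones to a sector above it. A
nonradiating potential does both. A Carlson type argument in the order of the
resonance then shows that a contour integral which interpolates the
coefficients vanishes for all energies and angular momenta, physical or not.
Two limits of this identity force $U$ to vanish for large $r$, and an Abel
equation carries the vanishing to the center.

Besides the scheme of \cite{CLT}, we borrow complex scaling \cite{AC,Si2} and
its combination with Carlson's theorem \cite{Si1} from Schr\"odinger theory.
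The second of the two limits resembles Heggie's evaluation of adiabatic
encounters \cite{He}. The expansion (\ref{spec}) below is standard \cite{BT}.

Constants $c,C>0$ may depend on the steady state, on $\lambda$ and on the
degree $\ell$ of $Y$.

\subsection{Orbits and channels}\label{orbits}
Let $L=|x\times v|$. We label orbits by their pericenter and apocenter,
$r_\pm=a(1\pm\ec)$, and define $W$ and $Q$ by
\begin{equation}\label{W}
r^2\dot r^2=W(r)=2r^2(E-\Phi(r))-L^2=(r-r_-)(r_+-r)Q(r).
\end{equation}
In particular $L^2=r_-r_+Q(0)$. The time $t$ and the polar angle $\varphi$ in
the orbital plane are measured from the pericenter. With
$r=a(1-\ec\cos\eta)$,
\begin{equation}\label{dt}
dt=\frac{r\,dr}{\sqrt W}=\frac{r\,d\eta}{\sqrt Q},\qquad
d\varphi=\frac{L}{r^2}\,dt .
\end{equation}
Let $T$ and $\Theta$ be their increments over one radial period.

\begin{Lemma}\label{L1}
(i) $Q=(r+r_-)(r+r_+)P$, with $P$ positive and real analytic in
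$(r_-,r,r_+)\in[0,\infty)^3$. The functions $E,L,T,\Theta$ are real analytic
in $(a,\ec)\in[0,\infty)\times[0,1]$. Also $T>0$, and $T,\Theta$ are constant
on $a=0$. The logarithms of $Q,-E,L,T,\Theta$ have bounded first and second
derivatives in $\log a$, at fixed $\ec$ and $r/a$.

(ii) There is $R_1$ such that, for
$r_-,r\in\cD:=[0,\infty)\cup\{s\in\CC:|s|\ge R_1\}$ and large complex $r_+$,
\begin{equation}\label{Q}
-1/E=2a+O(1),\qquad aQ(r)=\kappa(r_-,r)\big(1+O(|r_+|^{-1})\big).
\end{equation}
Here $\kappa(r,s)=1+O\big((1+|r|)^{-1}(1+|s|)^{-1}\big)$. We have
$|\kappa-1|\le1/2$ if $\max(|r|,|s|)\ge R_1$, and
$\kappa\asymp(r+s)/(1+r+s)$ if $r,s\ge0$. All terms in (\ref{Q}) are
holomorphic in the variables of modulus greater than $R_1$, and real for
nonnegative variables.

(iii) Suppose also that $r_->0$ or $|r_-|\ge2R_1$, that $|r_-|\le2|r_+|$, and
that $\arg r_+$, $\arg r_-$ and their difference are less than $2\pi/3$ in
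modulus. Then the continuations of $T$ and $\Theta$ satisfy
\begin{equation}\label{T}
T=2\pi a^{3/2}+O(|r_+|^{1/2}),\qquad \Theta=O(1).
\end{equation}
\end{Lemma}

The proof is in Appendix \ref{pL1}.

\begin{Note}\label{real}
Consider one of these terms, of size $O(B)$, at a point where the hypotheses
hold with a fixed margin and all variables have $|\arg|\le\vartheta$. Its
imaginary part is $O(B\vartheta)$. To see this, rotate the variables to the
positive axis and use Cauchy's estimates in their logarithms.
\end{Note}

Differentiating $W(r_\pm)=0$ gives
\begin{equation}\label{J}
dE\,d(L^2)=J\,dr_-dr_+,\qquad J=\tfrac12\ec\,Q(r_-)Q(r_+).
\end{equation}
Up to a null set, a point of phase space is given by $(r,\dot r,L)$ and a
frame in $SO(3)$ with first axis along $x$ and third axis along $x\times v$.
The flow turns the frame about its third axis at the rate $L/r^2$. Expand in
the characters $e^{im\varphi}$ of this rotation, and then in Fourier series
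along the radial motion. Then $\Omega$ becomes multiplication by
\[
\omega_{nm}(a,\ec)=(2\pi n-m\Theta)/T,\qquad n,m\in\ZZ .
\]
We call $(n,m)$ a channel. Each $\omega_{nm}$ is analytic and tends to $0$ as
$a\to\infty$. Hence \emph{$\Omega$ has no nonzero eigenvalue}.

Let $Y$ have degree $\ell$ and mean square $1$. By Schur's relations, the
$m$th component of $Y(x/r)$, as a function of the frame, has mean square
$p_m=\frac{4\pi}{2\ell+1}|Y_\ell^m(\pi/2,0)|^2$, $|m|\le\ell$. Here
$\sum p_m=1$, and $p_m>0$ when $\ell-m$ is even. For bounded $f$ we get
\begin{equation}\label{spec}
\langle \tilde uY,f(a,\Omega)\,uY\rangle_\cH=\sum_{|m|\le\ell}\sum_{n\in\ZZ}
p_m\iint f(a,\omega_{nm})\,\overline{\tilde u_{nm}}\,u_{nm}\,\mu\,
\frac{da}a\,d\ec ,
\end{equation}
where $\mu=8\pi^2|F'|TJa^2$ and
\begin{equation}\label{unm}
u_{nm}=\frac1T\int_{-T/2}^{T/2}u(r(t))\,e^{i(\omega_{nm}t+m\varphi(t))}\,dt .
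\end{equation}

\subsection{Step 1. Boundary values of $\cK$}
Let $\chi_R=\chi(a/R)$, where $\chi$ is smooth, $0\le\chi\le1$, $\chi=0$ on
$[0,1/4]$ and $\chi=1$ on $[1/2,\infty)$.

\begin{Proposition}\label{far}
Fix $\lambda>0$ and $Y$. For large $R$ and nonreal $z$ with
$|z-\lambda|\le\lambda/4$,
\[
\|\iota^*\chi_R^2\,\Omega(\Omega-z)^{-1}\iota\|_{X_Y\to X_Y}\le C/R .
\]
Also $\partial_a\omega_{nm}\neq0$ if $\omega_{nm}=\lambda$, $|m|\le\ell$ and
$a$ is large.
\end{Proposition}

\begin{Proposition}\label{LAP}
For each $Y$ there is a countable set $\mathcal Z\ni0$ such that, for
$\lambda\in\RR\setminus\mathcal Z$, the restriction of $\cK(z)$ to $X_Y$ has
norm limits $\cK_\pm(\lambda)$ as $z\to\lambda$, $\pm\Im z>0$.
\end{Proposition}

The proofs are in \S\ref{pfar} and \S\ref{pLAP}.

\subsection{Step 2. The open channels are empty}\label{S2}
From here to \S\ref{pT3}, $U=uY$ is real and nonradiating at $\lambda>0$.
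Choose $m\in\{0,-1\}$ with $\ell-m$ even, and put
\[
\psi=\lambda t+m\varphi,\qquad \Psi=\lambda T+m\Theta,\qquad
M=\int_0^{T/2}u(r)\cos\psi\,dt .
\]

\begin{Proposition}\label{res}
If $a$ is large, $0<\ec<1$ and $\Psi\in2\pi\ZZ$, then $M=0$.
\end{Proposition}

\begin{proof}
Let $\nu$ be the spectral measure of $\iota U$ for $\Omega$, and let
$z=\lambda e^{i\epsilon}$. By Definition~\ref{nonrad},
\[
\int\frac{\omega\,\Im z}{|\omega-z|^2}\,d\nu(\omega)
=\Im\langle U,\cK(z)U\rangle\to0 .
\]
The contribution of $\omega\le0$ tends to zero. Therefore
$\nu([\lambda-\epsilon,\lambda+\epsilon])=o(\epsilon)$. On an orbit with
$\Psi=2\pi n$ we have $\omega_{nm}=\lambda$ and $u_{nm}=2M/T$. If $M\neq0$
there, then (\ref{spec}), the continuity of $u_{nm}$ and
$\partial_a\omega_{nm}\ne0$ give
$\nu([\lambda-\epsilon,\lambda+\epsilon])\ge c\epsilon$, a contradiction.
\end{proof}

\subsection{Step 3. Continuation to a sector}

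\begin{Proposition}\label{sector}
For some $R$, $u$ extends holomorphically to $|\arg(r-R)|<3\pi/5$, and
$u=O(|r|^{-1/2})$ there.
\end{Proposition}

The proof is in \S\ref{psector}. Put $\theta_1=5\pi/9$. Fix $R_*$ so large
that this sector contains
\[
\Sigma=\{r:|r|\ge R_*,\ |\arg r|\le\theta_1\}.
\]
It is essential that $\theta_1>\pi/2$.

\subsection{Step 4. From resonant orbits to all orbits}
Let $\mathcal P=\{(E,L):E<0,\ L>0,\ L^2>C_*(1+|E|)\}$, with $C_*$ large. This
set is connected, and its points need not correspond to real orbits. Put
\[
w(r)^2=-W(r)=L^2-2r+2|E|r^2+O(1),\qquad w(R_*)>0 .
\]
Let $\Gamma_+$ be the path from $R_*$ along a circle to $R_*e^{i\theta_1}$,
along a ray to $\rho e^{i\theta_1}$, along a circle back to $\rho$, and along
the real axis to $+\infty$. Here $\rho=\rho(E,L)$ is so large that $2|E|r^2$
dominates $w^2$ for $|r|\ge\rho$. Let $\Gamma_-$ be the mirror image of
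$\Gamma_+$.

The function $w$ has no zeros on $\Gamma_\pm$. Indeed, $L^2$ dominates on the
small arc. On the upper ray the three main terms of $w^2$ have arguments $0$,
$-4\pi/9$ and $-8\pi/9$, so they cannot cancel. Following the argument along
the path, we find $w\sim-\sqrt{2|E|}\,r$ at the end of both paths. Hence
\begin{equation}\label{N}
N(E,L)=\int_{\Gamma_+-\Gamma_-}u(r)\,e^{S(r)}\,\frac{r\,dr}{w(r)},\qquad
S(r)=\int_{R_*}^r\Big(\lambda s+\frac{mL}{s}\Big)\frac{ds}{w(s)},
\end{equation}
converges exponentially. It is independent of $\rho$ and real analytic on
$\mathcal P$.

\begin{Proposition}\label{carlson}
$N=0$ on $\mathcal P$.
\end{Proposition}

\begin{Proposition}\label{tail}
If $N=0$ on $\mathcal P$, then $u(r)=0$ for $r\ge R_*$.
\end{Proposition}

The proofs are in \S\ref{pcarlson} and \S\ref{ptail}.

\subsection{End of proof of Theorem \ref{T3}}\label{pT3}
Fix a pericenter $p\in(0,R_*)$. By (\ref{T}), $\Psi\to\infty$ as
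$r_+\to\infty$. So Proposition \ref{res} applies along a sequence
$r_+\to\infty$. By (\ref{Q}), $W(r)/(r-p)\to2\kappa(p,r)$ uniformly on
$[p,R_*]$, and $L^2\to2p\kappa(p,0)$. Since $u=0$ beyond $R_*$, we obtain
\[
\int_p^{R_*}\frac{k(p,r)}{\sqrt{r-p}}\,u(r)\,dr=0,\qquad
k(p,r)=\frac{r\cos\psi}{\sqrt{2\kappa(p,r)}} .
\]
The limiting phase $\psi$ is $\sqrt{r-p}$ times a smooth function. Thus $k$ is
smooth for $0<p\le r$, and $k(p,p)>0$. Multiply by $(p-s)^{-1/2}$, integrate
over $s<p<R_*$ and differentiate in $s$. The result is a homogeneous Volterra
equation of the second kind, with continuous kernel on each $[s_0,R_*]$,
$s_0>0$. Hence $u=0$. \qed

\subsection{Proof of Theorem \ref{T2}}\label{pT2}
Let $\Pi$ be the orthogonal projection on $\cR=(\ker D)^\perp$, and
$j=\Pi\iota$. Note that $\partial_k\Phi=-Dv_k\in\cR$. Also $v_k\in\cR$, as the
limit of $D(x_k1_{E<-1/n})$. We use the following form of Antonov's stability
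theorem.

\begin{Lemma}\label{antonov}
$\|j\|\le1$, and $\ker(1-j^*j)=\cN$.
\end{Lemma}

A proof is included in Appendix \ref{pantonov}. The flow preserves $\cR$ and
the energy $\langle g,Ag\rangle$, and fixes $\cN$ pointwise. On $\cR$ the
energy is $\|g\|^2-\|j^*g\|^2$. By Lemma \ref{antonov} and the compactness of
$j$, it defines an equivalent Hilbert norm on $\cR/\cN$.

Suppose $\cL g=\lambda g$ with $\lambda\ne0$ and $g\neq0$. Then
$g\in\cR\setminus\cN$, so conservation of energy makes $\lambda$ real. With
$U=-\iota^*g$ we have $(\Omega-\lambda)g=-\Omega\iota U$. Since $\lambda$ is
not an eigenvalue of $\Omega$, the spectral theorem gives
\[
\cK(z)U=-\iota^*(\Omega-z)^{-1}(\Omega-\lambda)g\to U,\qquad
z=\lambda e^{\pm i\epsilon},\ \epsilon\downarrow0 .
\]
By Theorem \ref{T3}, $U=0$. Then $\Omega g=\lambda g$, which is impossible.
\qed

\subsection{Proof of Theorem \ref{T1}}\label{pT1}
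{\bf (1)} \emph{The stationary part.} Let $g_0=(1-\Pi)g(0)$. The operator
$\Pi A\Pi$ on $\cR$ is self-adjoint and Fredholm, with kernel $\cN$, and
$\Pi Ag_0\perp\cN$. So there is $g_1\in\cR\ominus\cN$ with
$\Pi A(g_0+g_1)=0$. The function $g_s=g_0+g_1$ is stationary. It has zero
momentum, because $\langle v_k,g_s\rangle=\langle v_k,Ag_s\rangle=0$. We set
$U_\infty=-\iota^*g_s$, subtract $g_s$, and assume from now on that
$g(0)\in\cR$.

{\bf (2)} \emph{Point spectrum.} The flow induces a unitary group $e^{itB}$ on
$\cR/\cN$. The domain of $B$ consists of the classes $[g]$ of elements of the
domain of $\cL$. If $\cL g=\lambda g+n$ with $n\in\cN$ and $\lambda\ne0$, then
$g+n/\lambda=0$ by Theorem \ref{T2}. So $B$ has no nonzero eigenvalue.

If $\cL g\in\cN$, we can subtract a combination of the $v_k$ to get $\cL g=0$.
Then $Ag\perp\cR$, the energy vanishes, and $g\in\cN$. Thus the $[v_k]$ form
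an orthonormal basis of $\ker B$.

{\bf (3)} \emph{Absolute continuity.} Fix $Y$ and $\lambda\notin\mathcal Z$.
Since $\cK(z)=\iota^*\iota+z\,\iota^*(\Omega-z)^{-1}\iota$, we have
$\cK_-=\cK_+^*$ and $(\cK_+-\cK_-)/(i\lambda)\ge0$. If $\cK_+U=U$, the form of
this nonnegative operator vanishes at $U$. So $\cK_-U=U$, and $U=0$ by Theorem
\ref{T3}. By the Fredholm alternative, $(1-\cK(z))^{-1}$ is bounded on $X_Y$
for $z$ near $\lambda$ with $\Im z>0$.

For $V\in X_Y$ let
\[
V_z=z^{-1}(1-\cK(z))^{-1}(\cK(z)-j^*j)V,\qquad
g_z=(\Omega-z)^{-1}(jV+\Omega\iota V_z).
\]
Then $\iota^*g_z=V_z$ and $(\cL-z)g_z=jV$. Therefore
\[
\langle[jV],(B-z)^{-1}[jV]\rangle=\langle jV,Ag_z\rangle_\cH
=\langle(1-j^*j)V,V_z\rangle_X
\]
is bounded for these $z$. It follows that the singular part of the spectral
measure of $[jV]$ is carried by the countable set $\mathcal Z$. That measure
has no atoms, by (2) and because $\iota^*v_k=0$. Hence $[jV]$ lies in the
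absolutely continuous subspace of $B$. By linearity and density this holds for
all $V\in X$.

{\bf (4)} \emph{Convergence.} Write $g(t)=g^\perp(t)+\xi(t)\cdot\nabla\Phi$
with $g^\perp\perp\cN$. Conservation of energy bounds $g^\perp(t)$. So
$\iota^*g^\perp(t)=-U(t)-\xi(t)\cdot\nabla\Phi$ stays in a compact subset of
$X\ominus\cN$. By (3) and the Riemann--Lebesgue lemma,
\[
\langle V,(1-j^*j)\iota^*g^\perp(t)\rangle=\langle jV,Ag(t)\rangle\to0
\qquad(V\in X).
\]
Every limit point of $\iota^*g^\perp(t)$ therefore lies in $\cN$, and so is
zero. This proves (\ref{damp}).

Finally, $\|\partial_k\Phi\|_\cH^2\,\dot\xi_k=\langle
D\partial_k\Phi,Ag(t)\rangle$. By the mean ergodic theorem, the time average
of $[g(t)]$ tends to $\sum_k\langle v_k,g(0)\rangle[v_k]$. Hence
$\xi_k(t)/t\to\langle v_k,g(0)\rangle$. For spherically symmetric data,
$g(t)\perp\cN$ and $\xi=0$. \qed

\section{Proofs of intermediate steps}

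\subsection{Proof of Proposition \ref{far}}\label{pfar}
Let $s=\log a$, with $a$ large. All $s$-derivatives are taken at fixed $\ec$.

{\bf (1)} By (\ref{T}), $\log T-3s/2$ converges uniformly in $\ec$. Its second
derivative is bounded by Lemma \ref{L1}(i), so $\partial_s\log T\to3/2$. For
$\omega=\omega_{nm}$,
\[
\partial_s\omega=-\omega\,\partial_s\log T-m\,\partial_s\Theta/T .
\]
Thus there is $s_0$, independent of $n$ and $\ec$, with the following
property. On $I=\{s\ge s_0:|\omega-\lambda|\le\lambda/2\}$ we have
$-3\lambda\le\partial_s\omega\le-\lambda/2$ and $|\partial_s^2\omega|\le C$.
This proves the last assertion, and shows that $I$ is empty or an interval of
length at most $2$.

If $f_1,f_2\in H^1(\RR)$ vanish for $s\le s_0$, then
\begin{equation}\label{oned}
\Big|\int\frac{f_1f_2}{\omega-z}\,ds\Big|\le C\|f_1\|_{H^1}\|f_2\|_{H^1}.
\end{equation}
Indeed, $|\omega-z|\ge\lambda/4$ outside $I$. On $I$, write
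$(\omega-z)^{-1}=\partial_s\log(\omega-z)/\partial_s\omega$ and integrate by
parts. The logarithm is bounded in $L^2(I)$, and at each endpoint either it is
bounded or $f_1f_2=0$.

{\bf (2)} We claim that $|\partial_sr|\le Cr$ and $|\partial_s\varphi|\le C$
at fixed $\tau=t/T\in[-\frac12,\frac12]$. At fixed $\eta$, (\ref{dt}) and
Lemma \ref{L1} give $\partial_sr=r$, $|\partial_st|\le C|t|$ and
$|\partial_s\varphi|\le C$. By (\ref{Q}),
$\partial_\eta t\asymp\sqrt{ar(1+r)}$, which increases with $|\eta|$. So
$|t|\le C|\eta|\,\partial_\eta t$, and $|\partial_s\eta|\le C|\eta|$ at fixed
$\tau$. The claim follows from
\[
|\eta\,\partial_\eta r|=a\ec|\eta\sin\eta|\le Cr,\qquad
|\eta\,\partial_\eta\varphi|\le C|\eta|\sqrt{r_-r_+}/r\le C .
\]

{\bf (3)} The $u_{nm}$ are the Fourier coefficients in $\tau$ of
$u(r)e^{im(\varphi-\Theta\tau)}$. By (2) and Parseval's identity,
\[
\sum_n\big(|u_{nm}|^2+|\partial_su_{nm}|^2\big)\le
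\frac CT\int_{-T/2}^{T/2}\big(|u|^2+r^2|u'|^2\big)\,dt .
\]
Assumption \ref{A1} gives $|EF''|\le C|F'|$, so $|\partial_s\log\mu|\le C$.
Use $\Omega(\Omega-z)^{-1}=1+z(\Omega-z)^{-1}$ in (\ref{spec}), and apply
(\ref{oned}) to $\chi_R\sqrt\mu\,\overline{\tilde u_{nm}}$ and
$\chi_R\sqrt\mu\,u_{nm}$. By the Cauchy--Schwarz inequality, the form to be
estimated is at most $C\,\mathsf n(\tilde u)\,\mathsf n(u)$, where
\[
\mathsf n(u)^2=\iint_{a\ge R/4}|F'|\,\big(|u|^2+r^2|u'|^2\big)\,dx\,dv .
\]
On this region $|F'|\le C\max(R,r)^{-3/2}$ and $|v|^2\le C/r$. Hence
$r^2\int_{a\ge R/4}|F'|\,dv\le C/R$. Hardy's inequality now gives
$\mathsf n(u)^2\le CR^{-1}\|uY\|_X^2$. \qed

\subsection{Proof of Proposition \ref{LAP}}\label{pLAP}
Let $\mathcal Z$ consist of $0$, the values of the $\omega_{nm}$ at $a=0$, and
the critical values of their restrictions to $0<\ec<1$, to $\ec=0$ and to
$\ec=1$, with $a>0$. A real analytic function has at most countably many
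critical values \cite{SS}, so $\mathcal Z$ is countable.

By Note \ref{sym} we may take $\lambda>0$. By Proposition \ref{far} it is
enough to treat $\iota^*(1-\chi_R^2)(\Omega-z)^{-1}\iota$ for fixed $R$. We
may insert a smooth cutoff in $\Omega$ to a small neighborhood of $\lambda$,
since the remainder is continuous at $z=\lambda$. Then only finitely many
channels occur in (\ref{spec}), and $a$ stays in a compact subset of
$(0,\infty)$.

The functional $u\mapsto u_{nm}(a,\ec)$ on $X_Y$ is H\"older continuous in
$(a,\ec)$, in norm, up to $\ec=0$ and $\ec=1$. To see this, write
\[
u_{nm}=\frac1T\int_{-\pi}^\pi r^{1/2}u(r)\cdot(r/Q)^{1/2}
e^{i(\omega_{nm}t+m\varphi)}\,d\eta .
\]
The first factor is in $H^1$ as a function of $\log r$, with norm at most
$C\|uY\|_X$. It is thus bounded and $\frac12$-H\"older in $\log r$. The second
factor is bounded, so $|\eta|<\delta$ contributes $O(\delta)$. For
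$|\eta|\ge\delta$ we have $r,Q\ge c\delta^2$. Computing $t$ and $\varphi$ from
the apocenter, we see that $\log r$ and the second factor are Lipschitz in
$(a,\ec)$, with constants bounded by a power of $1/\delta$. Optimizing in
$\delta$ gives the claim.

Near a point where $\omega_{nm}=\lambda$, either $(\omega_{nm},\ec)$ or
$(\omega_{nm},a)$ are smooth coordinates. At boundary points the first pair
can be used. After a partition of unity, the operator is therefore a finite
sum of integrals $\int k(\omega)(\omega-z)^{-1}d\omega$, where $k$ is operator
valued, H\"older continuous and compactly supported. These have one-sided norm
limits by the Plemelj--Privalov theorem. \qed

\subsection{Proof of Proposition \ref{sector}}\label{psector}
Let $z=\lambda e^{-i\epsilon}$ with $0<\epsilon\le\pi/20$. In this subsection
$m$ ranges over $|m|\le\ell$, and $\psi=zt+m\varphi$, $\Psi=zT+m\Theta$. We
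fix a large $R$. Constants $C_R$ depend on $R$ but not on $\epsilon$. Let
\[
\mathbb S=\{R+se^{-i\theta}:s\ge0,\ 0\le\theta\le3\pi/5\}.
\]
Let $\cY$ be the Banach space of bounded continuous functions on $\mathbb S$
that are holomorphic in its interior. We consider functions $q$ that are
continuous on $(0,R)$, belong to $\cY$ on $\mathbb S$, and satisfy
\[
\|q\|_*=\sup_{(0,R)}r^{1/2}|q|+\sup_{\mathbb S}|q|<\infty .
\]
Elements of $\cY$ are extended by zero to $(0,R)$.

{\bf (1)} \emph{The induced density.} The periodic solution of
$\dot h+i\dot\psi h=q$ on a radial orbit is
\begin{equation}\label{h}
h_m(t)=\frac1{1-e^{-i\Psi}}\int_{t-T}^te^{-i(\psi(t)-\psi(t'))}q(r(t'))\,dt'.
\end{equation}
Let $h_m^\pm$ be its values at the two passages through $r$. We have
$\Omega(\Omega-z)^{-1}=1-iz(D+iz)^{-1}$. So if $qY\in X$, then
$-\Delta\cK(z)(qY)=4\pi\varrho Y$, where by (\ref{J})
\begin{equation}\label{rho}
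\varrho(r)=\frac\pi r\sum_\pm\int_0^rdr_-\int_r^\infty dr_+\,
\frac{-F'(E)J}{\sqrt{W(r)}}\Big(q(r)-iz\sum_mp_mh_m^\pm\Big).
\end{equation}

For $r=R+\zeta\in\mathbb S$, $\zeta\neq0$, we define $\varrho(r)$ by the same
formulas, replacing the positive axis by the broken line
$[0,R]\cup(R+\zeta[0,\infty))$. Thus $r_-$ precedes $r$ on this line, $r_+$
follows it, and the orbit is the arc between them, traversed back and forth.
We take the principal square root of each factor in (\ref{W}) and (\ref{Q}).
If the ray is parametrized as $R+\zeta x$ with $x\ge0$, all integrands are
holomorphic in $\zeta$.

{\bf (2)} \emph{Decay along complex orbits.} Put $\theta=-\arg\zeta$ and
$\vartheta=|\arg r_+|$. Every point $s$ of the orbit satisfies
$|\arg s|\le\vartheta\le\theta$ and $|s|\le1.1|r_+|$. Also $|a|\asymp|r_+|$
and $c\vartheta\le-\arg a\le\vartheta$.

Let $s$ lie on the ray. By (\ref{Q}),
\[
d\psi=\frac{z\,a^{1/2}s\,ds}{\sqrt{(s-r_-)(r_+-s)}}\,\big(1+O(1/R)\big).
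\]
By Note \ref{real}, the last factor has argument $O((\vartheta+\epsilon)/R)$.
The argument of the first factor is minus
\[
\epsilon+\tfrac12|\arg a|+|\arg s|+\tfrac12\big(\theta-|\arg(s-r_-)|\big).
\]
Since $|\arg s|\le|\arg(s-r_-)|\le\theta$, this number lies between
$\epsilon+c\vartheta$ and $\epsilon+3\theta/2\le19\pi/20$. For large $R$ we
conclude that
\begin{equation}\label{decay}
\Im d\psi\le-c(\vartheta+\epsilon)|dt|\qquad\text{on the ray}.
\end{equation}

On the real part of the orbit, $r_-<s<R$, we have
$|r_+|/|r_+-s|\le C_R/(R-s)$. Hence by (\ref{Q}),
\[
s^{-1/2}|dt|+|d\psi|\le
C_R\Big(1+\frac{\sqrt{r_-}}s\Big)\frac{ds}{\sqrt{(s-r_-)(R-s)}},
\]
whose integral is at most $C_R$. Over the whole orbit,
$\int|dt|\le C_R|r_+|^{3/2}$. Together with (\ref{decay}), this bounds the
integral in (\ref{h}) by
\[
C_R\|q\|_*\min\big(|r_+|^{3/2},(\vartheta+\epsilon)^{-1}\big).
\]
Next, (\ref{T}) and Note \ref{real} give
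$\Im\Psi\le-c|r_+|^{3/2}(\vartheta+\epsilon)$. So
$|1-e^{-i\Psi}|\ge c\min(1,|r_+|^{3/2}(\vartheta+\epsilon))$, and
\[
|h_m^\pm|\le\frac{C_R\|q\|_*}{\vartheta+\epsilon}
\le\frac{C_R\|q\|_*}{|\arg r|+\epsilon}.
\]
Finally, $|F'J/\sqrt W|\le C|r_+|^{-3}|r-r_-|^{-1/2}|r_+-r|^{-1/2}$.
Integrating in (\ref{rho}), we obtain
\begin{equation}\label{rhobound}
|\varrho(r)|\le\frac{C_R\|q\|_*}{|r|^3(|\arg r|+\epsilon)} .
\end{equation}
By dominated convergence, $\varrho$ is continuous on $\mathbb S\setminus\{R\}$
and holomorphic in the interior.

{\bf (3)} \emph{The Poisson equation.} Put
\[
y(r)=\frac{4\pi}{2\ell+1}\Big(r^{-\ell-1}\int_{R-iR}^rs^{\ell+2}\varrho\,ds
+r^\ell\int_r^{r-i\infty}s^{1-\ell}\varrho\,ds\Big)
\]
and $\cT_\epsilon q=y-y(R)(R/r)^{\ell+1}$. Route the first integral along
straight segments through $r-i|r|$. Off the vertical segment $[r-i|r|,r]$,
both paths have $|\arg s|\ge\pi/4$. On that segment the two kernels combine to
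$O(|r-s|)$, and $|r-s|\le|\Im s|$. Thus (\ref{rhobound}) gives
\begin{equation}\label{ybound}
|y|\le C_R\|q\|_*\frac{\log|r|}{|r|},\qquad
|y'|\le C_R\|q\|_*\frac{\log|r|+|\log(|\arg r|+\epsilon)|}{|r|^2}.
\end{equation}
Two points of $\mathbb S$ at a small distance $d$ can be joined by going down
by $d$, across, and up. So $y$ has modulus of continuity
$C_R\|q\|_*d\log(1/d)$. By the Arzel\`a--Ascoli theorem,
\begin{equation}\label{cc}
\{\cT_\epsilon q:\|q\|_*\le1,\ 0<\epsilon\le\pi/20\}\ \text{ is precompact in }
\cY .
\end{equation}

{\bf (4)} \emph{Conclusion.} Identify $q$ with $qY$. Let $P_R$ be the
orthogonal projection of $X_Y$ on the subspace $X^R$ of functions that vanish
for $r\le R$. By (\ref{ybound}), the restriction of $\cT_\epsilon q$ to the
real axis is in $X^R$. If $q\in X_Y$, this restriction equals $P_R\cK(z)q$,
since both solve the same exterior Dirichlet problem. Orbits that reach
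$r\ge R$ have $\chi_R=1$. So by Proposition \ref{far} we may assume
$\|P_R\cK(z)P_R\|\le1/2$.

A fixed point of $\cT_\epsilon$ in $\cY$ therefore vanishes on the real axis,
and hence identically. By (\ref{cc}), $1-\cT_\epsilon$ is invertible on $\cY$.
The function $u_0=(1-P_R)u$ equals $u(R)(R/r)^{\ell+1}$ for $r\ge R$, so
$\|u_0\|_*<\infty$. Let $q_\epsilon\in\cY$ solve
$q_\epsilon=\cT_\epsilon(q_\epsilon+u_0)$. On the real axis,
\[
q_\epsilon-P_Ru=P_R\cK(z)(q_\epsilon-P_Ru)+P_R(\cK(z)u-u).
\]
Since $u$ is nonradiating, $q_\epsilon\to P_Ru$ in $X$, and so pointwise on
$[R,\infty)$.

Suppose $\|q_\epsilon\|_\cY\to\infty$ along a sequence $\epsilon\to0$. By
(\ref{cc}), a subsequence of $q_\epsilon/\|q_\epsilon\|_\cY$ converges to a
unit vector of $\cY$ that vanishes on the real axis. This is impossible. So
$q_\epsilon$ is bounded, and by (\ref{cc}) it has a limit point in $\cY$. That
limit continues $P_Ru$ to $\mathbb S$, and is $O(|r|^{-1/2})$ by
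(\ref{ybound}). As $u$ is real, Schwarz reflection completes the proof. \qed

\subsection{Proof of Proposition \ref{carlson}}\label{pcarlson}
Let $\ec$ range over a compact interval of $(0,1)$ close to $1$, and let $a$
be large. The corresponding pairs $(E,L)$ fill a subset of $\mathcal P$ with
nonempty interior. So it suffices to prove $N=0$ for these.

By (\ref{Q}), the only zeros of $w$ in $\Sigma$ are $r_\pm$. Collapse
$\Gamma_\pm$ on the real axis. There $w=\mp i\sqrt W$ on $(r_-,r_+)$ and
$w=-\sqrt{-W}$ beyond $r_+$. This gives
\[
N=2i\,e^{S(r_-)}\big(M-I\sin(\Psi/2)\big),
\]
where
\[
I=\int_{r_+}^\infty u\,e^{-\beta(r)}\frac{r\,dr}{\sqrt{-W}},\qquad
\beta(r)=\int_{r_+}^r\Big(\lambda s+\frac{mL}s\Big)\frac{ds}{\sqrt{-W}} .
\]
Fix $\ec$. We show that $H(a)=M/\sin(\Psi/2)-I$ vanishes.

{\bf (1)} \emph{$H$ is holomorphic and $O(|a|^{3/2})$ for large $|a|$,
$|\arg a|\le2\pi/5$.} By (\ref{dt}) and (\ref{Q}),
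\begin{equation}\label{psi}
\partial_\eta\psi=\lambda a^{3/2}(1-\ec\cos\eta)\big(1+O(1/|a|)\big).
\end{equation}
For real $\eta$, Note \ref{real} shows that $\Im\partial_\eta\psi$ has the
sign of $\arg a$ and modulus at least $c|a|^{3/2}|\arg a|$. Hence
$|M|\le C|a|^{3/2}e^{|\Im\Psi|/2}$, and the zeros of $\sin(\Psi/2)$ are real.
They are simple, since $\Psi'(a)\sim3\pi\lambda a^{1/2}$. By Proposition
\ref{res}, they are zeros of $M$. Where the distance from $\Psi$ to $2\pi\ZZ$
is at least $1$, we have $|\sin(\Psi/2)|\ge ce^{|\Im\Psi|/2}$. The maximum
principle handles the remaining small neighborhoods of the zeros.

We continue $I$ by integrating over $r=r_++x$, $x>0$. On this path
$r-r_-=r(1+O(1-\ec))$, so
\[
d\beta=\lambda\frac{r\,dr}{\sqrt{-W}}\big(1+O(1/|a|)\big),\qquad
\arg d\beta=\tfrac12(\arg r+\arg a)+O(1-\ec)+O(1/|a|).
\]
Since $|\arg r|\le|\arg a|\le2\pi/5$, we get $\Re d\beta\ge c|d\beta|$. Thus
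$I$ is holomorphic and bounded.

{\bf (2)} \emph{$H=O(e^{-ca^{3/2}})$ for real $a$.} We have
\[
M-I\sin(\Psi/2)=\frac12\int u(r)\,e^{i\psi}\frac{r\,d\eta}{\sqrt Q},
\]
taken along the broken line through $-\pi+i\infty$, $-\pi$, $\pi$,
$\pi+i\infty$. Raise its horizontal part to $\Im\eta=\xi_0>0$, where
$\ec\cosh\xi_0<1$. Throughout this deformation $\Re r\ge ca$, so $r$ stays in
$\Sigma$. On the new horizontal part,
$\Im(\eta-\ec\sin\eta)\ge\xi_0-\ec\sinh\xi_0>0$. By (\ref{psi}),
$\Im\psi\ge ca^{3/2}\cosh\Im\eta$ on the whole new path. So
$H\sin(\Psi/2)=O(e^{-c_1a^{3/2}})$ for some $c_1>0$. This gives the claim at
distance at least $e^{-c_1a^{3/2}/2}$ from the zeros of the sine. It follows
at the remaining points because $H'$ is polynomially bounded, by (1).

{\bf (3)} As a function of $\zeta=a^{5/4}$, $a^{-3/2}H$ is bounded and
holomorphic in a right half plane. On the real axis it is
$O(e^{-c\zeta^{6/5}})$. By the Phragm\'en--Lindel\"of principle in the two
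quadrants, its product with $e^{k\zeta}$ is bounded for each $k>0$. That
product is therefore bounded by its supremum on the boundary line. Letting
$k\to\infty$ gives $H=0$. \qed

\subsection{Proof of Proposition \ref{tail}}\label{ptail}
Put $q=r^mu$. In (\ref{N}) take $E=-1/(2\delta^2)$, $L=b/\delta$ and
$\rho=2b$, where $0<\delta\le1$ and $b$ is large. Then
\[
\delta w=\sqrt{w_0^2+2\delta^2r^2\Phi},\qquad w_0=\sqrt{b^2+r^2},
\]
and $|w_0|\asymp b+|r|$ on the contour. Since
$\frac d{dr}\log\frac r{b+w_0}=\frac b{rw_0}$, we have, up to a nonzero factor
independent of $r$,
\begin{equation}\label{eS}
e^{S}=\Big(\frac r{b+w_0}\Big)^me^{\delta\lambda(w_0-b)+\mathcal E},\qquad
|\mathcal E(r)|\le C\delta^2\int_{R_*}^r\frac{|s|^2+b}{(b+|s|)^3}\,|ds| .
\end{equation}

{\bf (1)} \emph{The limit $\delta\to0$: $q$ is holomorphic at infinity.} Both
paths reach $r=2b$ with $w_0=-\sqrt5\,b$. By (\ref{eS}), the integrands on the
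two copies of $[2b,\infty)$ differ by a factor $1+O(\delta^2)$. Each copy
contributes $O(1/\delta)$ to $N/\delta$, so their difference tends to zero.
The rest of the contour is a closed curve around $\pm ib$. In the limit we get
\[
\oint q(r)\,(b+w_0)^{-m}\,\frac{r\,dr}{w_0}=0 .
\]
Since $\oint q\,r\,dr=0$, this gives $\oint q\,r\,dr/w_0=0$ for both values of
$m$. Differentiating in $b$ and integrating by parts, we obtain
$\oint q'\,dr/w_0=0$.

By Cauchy's estimates $q'=O(|r|^{-3/2})$ in $\Sigma$. Shrink the curve to an
arc from $-ib$ to $ib$ in the right half plane, and push that arc to infinity.
The result is
\[
\cA(ib)=\cA(-ib),\qquad\text{where}\quad
\cA(p)=\int_1^\infty q'(ps)\frac{ds}{\sqrt{s^2-1}} .
\]
The function $\cA$ is holomorphic and $O(|p|^{-3/2})$ in $\Sigma$, a sector of
opening greater than $\pi$. So the rule $\cA(-p)=\cA(p)$ extends it, with the
same bound, to a full neighborhood of infinity. Abel's inversion formula
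\[
q(r)=-\frac{2r}\pi\int_1^\infty\cA(rs)\frac{s\,ds}{\sqrt{s^2-1}}
\]
then shows that $q$ is holomorphic at infinity and vanishes there. Thus either
$q\equiv0$, or $q=\gamma r^{-k}(1+O(1/r))$ with $\gamma\ne0$ and $k\ge1$.

{\bf (2)} \emph{The limit $b\to\infty$ excludes the second case.} Take
$\delta=1$. Move the small arcs of the contour out to $|r|=\sqrt b$; no zero
of $w$ is crossed. On the rays, with $x=|r|^2/b^2\le4$,
\[
\frac{(\Re w_0)^2}{b^2}=\frac{|1-xe^{i\pi/9}|+1-x\cos\frac\pi9}2
\le\big(1-x\cos\tfrac\pi9\big)_++\frac x2\sin\tfrac\pi9\le1-\frac x{20}.
\]
Hence $\Re w_0-b\le-c|r|^2/b$ there. On the large arcs
$w_0=-r\sqrt{1+b^2/r^2}$, so $\Re w_0\le2b/3$. On $[2b,\infty)$, $w_0\le-r$.
By (\ref{eS}), $\mathcal E=O(|r|^3b^{-3}+b^{-1})$ for $|r|\le2b$, and
$\mathcal E=O(\log(r/b))$ beyond.

The large arcs and the real tails are therefore exponentially small in $b$. On
the rest put $r=\sqrt b\,\zeta$, and divide by $b^{-k/2}(2b)^{-m}$. By
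dominated convergence and Hankel's formula, $N=0$ implies
\[
0=\gamma\int_{\infty e^{-i\theta_1}}^{\infty e^{i\theta_1}}
\zeta^{1-k}e^{\lambda\zeta^2/2}\,d\zeta
=\frac{2\pi i\,\gamma\,(\lambda/2)^{k/2}}{\lambda\,\Gamma(k/2)},
\]
where the path passes to the right of $0$. This contradicts $\gamma\ne0$. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{L1}}\label{pL1}
Square brackets denote divided differences.

(i) Put $y=r^2$, $y_\pm=r_\pm^2$ and $V(y)=2y\Phi$, so that
$W=2Ey-L^2-V(y)$. We have $2V''=4\pi\rho_0+\Phi'/r>0$, and $V'$ increases to
$0$. Hence each pair $0<r_-<r_+$ belongs to exactly one bound orbit, and
\[
2E=V[y_-,y_+],\qquad W=(y-y_-)(y_+-y)P(y),\qquad P(y)=V[y_-,y,y_+].
\]
In particular $L=r_-r_+\sqrt{P(0)}$. With
$y=\frac12(y_++y_-)-\frac12(y_+-y_-)\cos\alpha$,
\[
T=\int_0^\pi\frac{d\alpha}{\sqrt{P(y)}},\qquad
\Theta=\pi+r_-r_+\int_0^\pi\frac{\sqrt{P(0)/P(y)}-1}{y}\,d\alpha .
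\]
This proves the statements on analyticity and on $a=0$.

The quantities $2E$ and $2P$ are averages of $V'$ and $V''$ over convex
combinations of their arguments. Assumption \ref{A1} gives
$|(y\partial_y)^kV^{(i)}|\le C|V^{(i)}|$ for $i,k\in\{1,2\}$. The bounds for
$E$, $Q$ and $L$ follow, and those for $T$ and $\Theta$ follow by (\ref{dt}).

(ii) Write $r^2\Phi=-r+G(r)$. Since $G$ is holomorphic at infinity, it is a
Lipschitz function of $1/(1+r)$ on $\cD$ when $R_1$ is large. So
$\kappa(r,s):=1-G[r,s]$ obeys the stated bound. The energy of the orbit with
turning points $r$ and $s$ is $-1/\Lambda(r,s)$, where
$\Lambda=(r+s)/\kappa(r,s)$. Thus $\Lambda=r+s+O(1)$ on $\cD\times\cD$. For
$r,s\ge0$, $\Lambda$ is positive and continuous, so $\Lambda\asymp1+r+s$.

From $W(r_-)=0$ we get
$W(r)=2(r^2-r_-^2)\big(\Lambda(r_-,r)^{-1}-\Lambda(r_-,r_+)^{-1}\big)$. That
is,
\[
aQ(r)=\kappa(r_-,r)\,\kappa(r_-,r_+)\,
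\frac{\Lambda(r_-,r_+)-\Lambda(r_-,r)}{r_+-r}.
\]
The last factor is $1+O(1/|r_+|)$. This is immediate if
$|r-r_+|\ge|r_+|/2$, and follows from Cauchy's estimate otherwise.

(iii) Integrate over the segment $[r_-,r_+]$ if $|r_-|\ge2R_1$, and over
$[r_-,2R_1]\cup[2R_1,r_+]$ otherwise. This path lies in $\cD$. Parametrize it
by $x\in[0,1]$, proportionally to arclength. Then
\[
|r|\ge c\big((1-x)|r_-|+x|r_+|\big),\qquad
\frac{|dr|}{\sqrt{|r-r_-||r_+-r|}}\le\frac{C\,dx}{\sqrt{x(1-x)}} .
\]
By (ii), $(aQ)^{-1/2}=1+O(1/|r|)$ on the path. The term $1$ gives the Kepler
period $2\pi a^{3/2}$, and the remainder gives $O(|r_+|^{1/2})$. Also
$|L^2/Q|\le C|r_-r_+|$, so that
\[
|\Theta|\le C\int_0^1\frac{|r_-r_+|^{1/2}\,dx}
{((1-x)|r_-|+x|r_+|)\sqrt{x(1-x)}}=C\pi .\qed
\]

\subsection{Proof of Lemma \ref{antonov}}\label{pantonov}
The result is classical, see \cite{An,DFB,KS,BT,LMR}. We give the proof to
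cover infinite support. It suffices to compare $\|\Pi U\|_\cH$ with $\|U\|_X$
for $U=uY$.

Let $\ell\ge1$. Then $\|\Pi U\|_\cH^2\le\int\sigma|U|^2dx$. By
(\ref{moments}), $\Phi'>0$ is a zero energy solution of $-\Delta-4\pi\sigma$
in the sector $\ell=1$. The ground state representation gives
\[
\|U\|_X^2-\int\sigma|U|^2dx\ge\int_0^\infty\Big(r^2\Phi'^2\,|(u/\Phi')'|^2
+(\ell(\ell+1)-2)|u|^2\Big)dr .
\]
The right side vanishes only if $u=0$, or if $\ell=1$ and $u$ is a multiple of
$\Phi'$. In the latter case $U\in\cN\subset\cR$ and equality holds.

Let $\ell=0$. Then $\Pi U$ is $U$ minus its time average along the orbit. On
$(0,T/2)$ the function $r\dot r$ is positive and vanishes at the ends. It
solves $\ddot f+kf=0$, where $k=4\pi\rho_0+\Phi'/r$. Hence
$\int k|f|^2dt\le\int|\dot f|^2dt$ for all $f\in H^1_0(0,T/2)$. Choose
$\dot f=\Pi U$. Integration by parts and the Cauchy--Schwarz inequality give
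$\int|\Pi U|^2dt\le\int k^{-1}|\dot U|^2dt$. Integrating over orbits and using
(\ref{moments}), we find
\[
\|\Pi U\|_\cH^2\le\int\frac{\rho_0\,|\nabla U|^2}{4\pi\rho_0+\Phi'/r}\,dx
<\|U\|_X^2\qquad(U\ne0).\qed
\]

\end{document}
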